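\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\sK}{\mathsf{K}}
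\newcommand{\sC}{\mathsf{C}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[The multiple cover formula in arbitrary deformation type]{The multiple cover formula for holomorphic-symplectic varieties of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiple cover formula for the reduced Gromov--Witten invariants of every irreducible holomorphic-symplectic variety with $b_2\geq 6$. It holds in all genera and at all primes outside a finite set that depends only on the deformation type. For generalized Kummer varieties of dimension $2n$ it suffices to exclude the primes dividing $n+1$. In $K3^{[n]}$-type no prime is excluded, which gives Oberdieck's conjecture. The proof uses a Noether--Lefschetz relation in mixed characteristic, whose correction term is carried by the stable maps that factor through Frobenius.
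\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{K3 surfaces and their Hilbert schemes}
Let $X$ be an irreducible holomorphic-symplectic variety of dimension $2n$, and let $\Lambda=H_2(X,\BZ)/\text{torsion}$, with its Beauville--Bogomolov form. Fix a genus $g$, a number $N$ of markings, and a tautological class $\alpha$ on $\Mbar_{g,N}$ (with $\alpha=1$ in the unstable range). For a curve class $\beta\neq0$ we put
\[
\CC(\beta)=\ev_*\big(\tau^*\alpha\cap[\Mbar_{g,N}(X,\beta)]^{\mathrm{red}}\big)\in H^*(X^N,\BQ),
\qquad \kappa=3g-3+N-\deg\alpha ,
\]
where $\tau$ is the map to $\Mbar_{g,N}$. By deforming $X$ one defines $\CC(\beta)$ for every nonzero $\beta\in\Lambda$, see Section~\ref{ss:inv}. A multiple cover formula expresses $\CC(\beta)$ through the invariants of primitive classes.

For K3 surfaces such a formula was conjectured by Oberdieck and Pandharipande \cite{OP1}. It has been proved in genus $0$ \cite{KMPS}, for the Katz--Klemm--Vafa integrals \cite{PT}, and in divisibility two \cite{BB}. Recently Oberdieck and Pandharipande \cite{OP2} proved it for point insertions with one Hodge class, and reduced the general case to a conjectural relative GW/PT correspondence. For the parallel question on abelian surfaces see \cite{BC,OP2}.

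Oberdieck \cite{O1} extended the conjecture to $K3^{[n]}$-type, where a sign enters, and established its first cases by Noether--Lefschetz theory. He then proved it for $g=0$ and $N\leq3$ \cite{O2}, using sheaves on the product of a K3 surface and a curve. He also predicted in \cite{O1} that the other deformation types obey a similar rule, but gave no statement, since the analogue of the sign was unknown.

\subsection{Arbitrary deformation type}
The group $\Spin(\Lambda_\BQ)$ acts on the ring $H^*(X,\BQ)$ by the representation of Looijenga--Lunts and Verbitsky (LLV). Our main result confirms the prediction away from finitely many primes.

\begin{thm}\label{thm:main}
Assume $b_2(X)\geq6$. There is an integer $D\geq1$, depending only on the deformation type of $X$, with the following property. Let $\beta=ad\lambda$, where $\lambda\in\Lambda$ is primitive and $a,d\geq1$ are integers with $d$ prime to $aD$. For each $k|d$ choose $\varphi_k\in\Spin(\Lambda_\BQ)$ which takes $d\lambda/k$ to a primitive class congruent to $d\lambda/k$ modulo $D$. Then for all $g,N,\alpha$,
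\[
\CC(\beta)=\sum_{k|d}k^{\kappa}\,\varphi_k^{-1}\,\CC\big(\varphi_k(\beta/k)\big).
\]
\end{thm}

The $\varphi_k$ always exist (Lemma~\ref{lem:orbit}). For $a=1$ the theorem reduces every class of divisibility prime to $D$ to primitive classes. In general it removes from the divisibility all primes not dividing $D$. The hypothesis on $b_2$ holds for all known examples, including the two types of O'Grady. The proof needs no model of $X$, so it applies equally to deformation types that have not been discovered.

\subsection{Generalized Kummer varieties and Hilbert schemes}
For the two infinite series we can name the primes. Let either
\begin{itemize}
\item $S$ be an abelian surface, $X=K_n(S)$ with $n\geq2$, and $D=n+1$; or
\item $S$ be a K3 surface, $X=S^{[n]}$ with $n\geq1$, and $D=1$.
\end{itemize}
Then $\Lambda=H_2(S,\BZ)\oplus\BZ A$, where $A$ is the exceptional curve class. We write $[\beta]$ for the coefficient of $A$; for $n=1$ both are zero. By Eichler's criterion and Markman's monodromy results (\cite{Ma}, \cite[Sec.~1]{O1}), every curve class in these deformation types is deformation equivalent to one of the form $d(\lambda+rA)$ with $\lambda\in H_2(S,\BZ)$ primitive.

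\begin{thm}\label{thm:series}
Let $\beta=d(\lambda+rA)$ with $\lambda$ primitive and $d$ prime to $D$. For each $k|d$ choose $\varphi_k\in\Spin(H_2(S,\BQ))$ which takes $d\lambda/k$ to a primitive class congruent to $d\lambda/k$ modulo $D$. Then for all $g,N,\alpha$,
\[
\CC(\beta)=\sum_{k|d}k^{\kappa}(-1)^{[\beta]+[\beta/k]}\,\varphi_k^{-1}\,\CC\big(\varphi_k(\beta/k)\big).
\]
\end{thm}

In $K3^{[n]}$-type this is the full conjecture of \cite{O1}, because the right side of that conjecture does not depend on the chosen isometries \cite[Sec.~2.3]{O1}. We make no claim about the primes dividing $D$ or about $b_2\leq5$, and we do not determine $D$ for O'Grady's examples.

\subsection{Noether--Lefschetz theory and Frobenius}
We apply the Gromov--Witten/Noether--Lefschetz relation of Maulik and Pandharipande \cite{MP} to a family over $W(\overline\BF_p)[[t]]$. The Noether--Lefschetz divisor of a class $\beta=p^m\gamma$ has $m+1$ branches through the closed point, and $\beta$ has a different divisibility on each of them. The reduced invariants of the branches differ because in characteristic $p$ the semiregularity cosection has zeros. It vanishes exactly on the maps that factor through Frobenius, and these correspond to maps of class $\beta/p$. Localizing to them gives a relation among the branches (Theorem~\ref{thm:rel}). The factor $p^{3g-3+N}$ appears as the degree of Frobenius on the stack of curves.

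The localization comes with a sign, which is trivial for odd $p$. For $p=2$ it is given by a Stiefel--Whitney class $w\in H^2(-,\mu_2)$, defined on any symplectic variety in characteristic $2$ whose form is locally exact (Section~\ref{ss:parity}). This class generalizes Oberdieck's sign.

Several ideas are borrowed. The localization is modelled on the cosection localization of Kiem and Li \cite{KL} and on the square root Euler classes of \cite{EG1,OT}. Proposition~\ref{prop:sr} is a $p$-adic version of Bloch's semiregularity theorem \cite{Bl}. The parity argument follows Mumford \cite{Mu}, the quadratic form in Section~\ref{ss:iso} is the one used by Bezrukavnikov and Kaledin \cite{BK}, and the flatness argument in Section~\ref{ss:general} is Deligne's \cite{De}.

\subsection{Convention}
Degrees are complex degrees. Chow groups have rational coefficients, and intersection theory over a regular base is as in \cite[\S20.1]{Fu}. We write $e(E,s)$ for the Euler class of a vector bundle localized by a section, and $\overline I$ for the integral closure of an ideal $I$.

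\section{The monodromy}

\subsection{Overview}
We treat Theorems~\ref{thm:main} and~\ref{thm:series} together, as cases I and II. In case I we put $\Lambda'=\Lambda$, $A=0$ and $[\beta]=0$, and we fix the integer $a$. In case II we put $\Lambda'=H_2(S,\BZ)$ and $a=1$. Let $\bG=\Spin(\Lambda'_\BQ)$. This section shows that the right sides of the theorems are well defined, and that in case I finitely many varieties carry all curve classes.

\subsection{Invariance}\label{ss:inv}
Consider the connected component of Teichm\"uller space containing $X$. The cohomology groups of its members are canonically identified. Let $\beta\in\Lambda$ be nonzero. By \cite{AV}, the pairs of a member and a K\"ahler ray for which $\beta$ is a Hodge class of positive degree correspond to the positive $3$-spaces in $H^2(X,\BR)$ that are orthogonal neither to $\beta$ nor to an MBM class. This set is connected, since the excluded loci have codimension $3$. Reduced invariants are constant under deformations that keep the class of Hodge type. So $\CC(\beta)$ can be defined on any projective member of such a pair, and it is equivariant under monodromy; compare \cite[Sec.~2.2]{O1}.

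The monodromy group has finite index in $O(H^2(X,\BZ))$ \cite{Ve}, and a subgroup of finite index acts on $H^*(X,\BQ)$ through the LLV representation \cite[Prop.~3.2]{So}. Thus in case I an arithmetic subgroup $\Gamma\subset\bG(\BQ)$ acts by monodromy operators. The group $\bG$ is isotropic over $\BQ$ and has real rank $3$, so every arithmetic subgroup is a congruence subgroup \cite{Ra,PR}.

In case II let $\Gamma\subset\Spin(\Lambda')$ be the principal congruence subgroup of level $D$. It acts by monodromy operators induced from $S$. For K3 surfaces see \cite[Sec.~1.3]{O1}. For abelian surfaces, $\Spin(\Lambda')=\SL(H^1(S,\BZ))$ is the monodromy group of $S$. By \cite{GS}, $H^*(K_n(S),\BQ)$ is naturally a sum of summands of the cohomology of varieties $S^j\times S[j']$ with $j'|n+1$. Hence the monodromy action of $\Gamma$ extends to an algebraic representation of $\bG$. This representation agrees with the LLV representation on a subgroup of finite index, and so everywhere.

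\subsection{Curve classes}

\begin{lemma}\label{lem:orbit}
The following hold in case I for every sufficiently divisible $D$, and in case II for the given $D$.
\begin{enumerate}
\item[(a)] Two primitive vectors of $\Lambda'$ that have the same square and are congruent modulo $D$ lie in one $\Gamma$-orbit.
\item[(b)] If the divisibility of $v\in\Lambda'$ is prime to $D$, there is $\varphi\in\bG(\BQ)$ such that $\varphi v$ is primitive and congruent to $v$ modulo $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\Gamma=\bG(\BQ)\cap\prod_\ell\Gamma_\ell$, with $\Gamma_\ell$ compact open and preserving $\Lambda'_\ell=\Lambda'\otimes\BZ_\ell$. Suppose $\Lambda'_\ell$ is even and unimodular. Then the primitive vectors of a given square form a homogeneous space over $\BZ_\ell$ with smooth connected stabilizers. By the theorems of Lang and Hensel, for every $j\geq0$ the subgroup of $\Spin(\Lambda'_\ell)$ of level $\ell^j$ is transitive on those in a given class modulo $\ell^j$. This covers all $\ell$ in case II, and almost all $\ell$ (with $j=0$) in case I. We let the remaining $\ell$ divide $D$. For these the $\Gamma_\ell$-orbits are open in their quadrics, uniformly on the compact set of primitive vectors.

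So for suitable $D$ the two vectors in (a) lie in one orbit of $\prod\Gamma_\ell$. They also lie in one orbit of $\bG(\BQ)$, by Witt's theorem and the surjectivity of the spinor norm on the stabilizer. The stabilizer in $\bG$ is an extension of an indefinite spin group in at least four variables by a unipotent group. Strong approximation for it gives (a).

If $\ell$ divides $v$ in (b), then $\Lambda'_\ell$ contains a hyperbolic plane, and so a primitive vector of square $v^2$. Hence $\bG(\BQ_\ell)$ moves $v$ to a primitive vector. Now use strong approximation for $\bG$.
\end{proof}

For $v$ and $\varphi$ as in (b) and $b\in\BZ$, define the \emph{primitive term}
\[
\CP(av+bA)=\varphi^{-1}\CC(a\varphi v+bA).
\]
It does not depend on $\varphi$, by (a) and because the stabilizer of a vector in $\Gamma$ is Zariski dense in its stabilizer in $\bG$. We record two consequences of the definition.
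\begin{enumerate}
\item[(P1)] $\CP$ commutes with parallel transport (of $X$ in case I, of $S$ in case II).
\item[(P2)] For fixed $b$, and on the vectors $v$ of fixed square and fixed class modulo $D$, $\CP$ is the restriction of a regular function on a $\bG$-orbit. In particular it is $\ell$-adically continuous.
\end{enumerate}
Both theorems assert that for $\beta=ad(\lambda+rA)$ the class $\CC(\beta)$ equals
\begin{equation}\label{eq:rhs}
\mathcal R(\beta)=\sum_{k|d}k^\kappa(-1)^{[\beta]+[\beta/k]}\,\CP(\beta/k).
\end{equation}

\subsection{A finite list of varieties}

\begin{lemma}\label{lem:list}
In case I there are finitely many polarized deformations $(X^{(j)},H_j)$ of $X$ such that the following holds for all but finitely many primes $p$. Every primitive class is $\Gamma$-equivalent to a Hodge class $\lambda$ on some $X^{(j)}$ which has $\lambda\cdot H_j>0$ and is not proportional to $H_j^{2n-1}$ modulo $p$.
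\end{lemma}

\begin{proof}
Let $Q$ be an integral lattice of rank at least $5$, with at least two positive and two negative directions. We claim that for non-isotropic $v\in Q$ the lattice $v^\perp$ contains a vector whose square is positive and bounded independently of $v$. Indeed, $v^\perp$ is indefinite of rank at least $4$, so it represents every nonzero integer that it represents locally \cite[Ch.~9, Thm.~1.5]{Ca}. For $\ell\nmid2\det Q$ it has a unimodular summand of rank $3$ over $\BZ_\ell$, and so represents everything. For the other $\ell$, no hyperplane of $Q\otimes\BQ_\ell$ is totally isotropic. By compactness $v^\perp$ represents an $\ell$-adic integer of bounded valuation, hence one of finitely many classes modulo squares of units. Each choice of such classes, one for each $\ell|2\det Q$, is attained by a positive integer. This proves the claim.

Apply the claim to a rescaling of $\Lambda$. The resulting vectors $h$ fall into finitely many $\Gamma$-orbits. Then apply it to the lattices $h^\perp$, which have rank $b_2-1\geq5$. The primitive isotropic vectors form finitely many orbits, and each is orthogonal to a positive plane. Altogether we find finitely many rational positive planes such that every primitive class is $\Gamma$-equivalent to a class $\lambda$ orthogonal to one of them.

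By the surjectivity of the period map, each plane is the period of a member of Picard rank $\rho=b_2-2$, which is projective. Choose on it $\rho+1$ ample classes $H$, any $\rho$ of which are independent. At least two of them have $\lambda\cdot H\neq0$. For large $p$ the classes $H^{2n-1}$ are pairwise independent modulo $p$, so at most one is proportional to $\lambda$. Finally add to the list the conjugate complex structures, on which the classes $-H$ are ample.
\end{proof}

\section{Noether--Lefschetz theory in mixed characteristic}

\subsection{Overview}
Fix a prime $p$ and an integer $m\geq1$. Let $\bk=\overline\BF_p$, $W=W(\bk)$, $K=W[1/p]$ and $R=W[[t]]$, and identify $\overline K$ with $\BC$. We describe the families over $R$ that we use, and prove a semiregularity theorem for them.

\subsection{Good families}
Let $\CX\to\Spec R$ be smooth and projective, with a closed non-degenerate relative $2$-form $\sigma$. Assume that the fiber $X$ over the $\overline K$-point $t=0$ is irreducible holomorphic-symplectic. Let $X_\bk$ be the special fiber and $T_\CX$ the relative tangent bundle.

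Let $\gamma\in H_2(X,\BZ)$ be the class of a $1$-cycle with rational coefficients, of positive degree for a polarization of $\CX$. The crystalline class of its specialization extends uniquely to a horizontal linear form on $H^2_{\mathrm{dR}}(\CX/R)\otimes K[[t]]$. The value of this form on $\sigma$ is the \emph{period} $\Pi_\gamma\in K[[t]]$. We suppose given a one-dimensional commutative formal group law $\CG$ over $R$ such that:
\begin{enumerate}
\item[(G1)] $\Pi_\gamma=\log_\CG(t)$;
\item[(G2)] $[p^m]_\CG(t)\notin pR$;
\item[(G3)] if $p=2$, then $\sigma$ is locally exact modulo $2$, and the coefficient of $x^2$ in $\log_\CG(x)$ lies in $R$.
\end{enumerate}
Since the invariant differential is integral, for every $p$ we have
\begin{equation}\label{eq:log}
\log_\CG(x)=\sum_{j\geq1}a_jx^j/j,\qquad a_j\in R,\quad a_1=1,\quad a_2\in2R .
\end{equation}

For $0\leq i\leq m$ put $h_i=[p^i]_\CG(t)$, and let $\Phi_0=t$ and $\Phi_i=h_i/h_{i-1}$. The coefficient of $x^2$ in $[p]_\CG(x)$ is $(p-p^2)a_2/2\in pR$. Therefore
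\begin{equation}\label{eq:Phi}
\Phi_i\in pR^\times+h_{i-1}^2R\qquad(i\geq1).
\end{equation}
By (G2) and \eqref{eq:Phi}, $V_i=R/(\Phi_i)$ is a discrete valuation ring, finite over $W$ of some degree $e_i$, with $e_0=1$. For $i<j$ the ring $R/(\Phi_i,\Phi_j)=V_i/(p)$ has length $e_i$. Hence the divisor $h_m=0$ is reduced, with branches $\Spec V_0,\dots,\Spec V_m$. Since $p^i\Pi_\gamma=\log_\CG(h_i)$, the period has a simple zero at the generic point of each branch. Let $X_i$ be the geometric generic fiber over $V_i$, so that $X_0=X$.

\begin{defn}
The family is \emph{good} if (G1)--(G3) hold and in addition:
\begin{enumerate}
\item[(G4)] for each $i\leq m$ there is a class $\gamma_i\in H_2(X_i,\BZ)$, represented by a rational $1$-cycle with the same specialization as $p^i\gamma$.
\end{enumerate}
\end{defn}

\subsection{Semiregularity}
For a map $f:C\to\CX$ from a prestable curve, the \emph{cosection} is the linear form
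\[
c(z)=\tr\sigma(z,df)\quad\text{on }H^1(C,f^*T_\CX),
\]
where $df\in H^0(f^*T_\CX\otimes\omega_C)$ and $\tr$ is the trace on $H^1(\omega_C)$. The class of a curve in $X_\bk$ will always mean its crystalline class.

\begin{prop}\label{prop:sr}
Let $V'$ be a discrete valuation ring finite over $W$, with uniformizer $\varpi$, and let $R\to V'$ be a local $W$-homomorphism. Let $C$ be a prestable curve over $V'$, and let $f:C\otimes V'/\varpi^b\to\CX$ be a map over $R$ whose special fiber has class $p^i\gamma$. Then $h_i\in(\varpi^b)$, and the obstruction $\mathrm{ob}$ to extending $f$ modulo $\varpi^{2b}$ satisfies
\[
c(\mathrm{ob})\equiv h_i\pmod{\varpi^{2b}}.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Let $e$ be the valuation of $p$ in $V'$. Map $P=W[[u]]$ onto $V'$ by $u\mapsto\varpi$, and let $\Fa_b$ be the preimage of $(\varpi^b)$. Call $\sum_{j\geq1}r_j/j$ an \emph{expansion of order $b$} if $r_j\in\Fa_b^j$ for all $j$ and $r_2\in2\Fa_b^2$. Such a series converges on the open unit disc.

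We claim that its sum determines $r_1$ modulo $\Fa_{2b}$. Suppose that the sum is zero, and note that $v_p(j)\leq j-2$ for $j\geq3$. If $b\geq e$, evaluate at $u=\varpi$. Each term with $j\geq2$ has valuation at least $jb-(j-2)e\geq2b$. If $b\leq e$, then $\Fa_b=(p,u^b)$. Modulo $u^{2b}$ each term with $j\geq2$ lies in $(p^2,pu^b)$, so $r_1\in\Fa_b^2$. This proves the claim.

\emph{Step 2.} Lift the image of $t$ to $t(u)\in uP$. Lift $C$ to a formal prestable curve over $P$ whose nodes persist at $u=0$. Choose disjoint sections $z_\nu$ in its smooth locus with affine complement. As $\CX$ is smooth, $f$ lifts to a map $f_0$ on the complement and to maps $f_\nu$ on the formal discs around the $z_\nu$. Take \'etale coordinates on $\CX/R$ near $f(z_\nu)$. On the punctured disc, $y_\nu=f_\nu-f_0$ has entries in the ideal generated by $\Fa_b$. The cochain $(y_\nu)$ represents $\mathrm{ob}$. Let $f_\zeta=f_0+\zeta y_\nu$ be the straight path. We claim that
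\begin{equation}\label{eq:period}
p^i\,\Pi_\gamma(t(u))=\sum_\nu\Res_{z_\nu}\int_0^1\sigma_{f_\zeta}(y_\nu,df_\zeta)\,d\zeta .
\end{equation}
There is a universal sign here, depending on the conventions for \v Cech complexes, which we absorb into $\tr$ and $\Res$.

The local lifts, together with the homotopies given by integration along the paths, define the crystalline pullback of \v Cech--de Rham cochains. It is defined on absolute forms over $W$, so it is compatible with the Gauss--Manin connection. Compose it with $\Omega^1_C\to\omega_C$ and the trace. The trace is a sum of residues along the $z_\nu$, and these commute with $d/du$. Absolute $2$-forms on the open sets of the cover contribute only coboundaries. Indeed, they are regular sections of $du\otimes\omega_C$, since $dx\wedge dy=d\log x\wedge dq$ at a node $xy=q(u)$. We thus obtain a horizontal linear form on $H^2_{\mathrm{dR}}(\CX/R)\otimes K[[u]]$, whose value on $\sigma$ is the right side of \eqref{eq:period}. At $u=0$ the residues can be computed on the simultaneous normalization of the curve. There the linear form is the crystalline class of $f_*[C_\bk]$, which is $p^i\gamma$. This proves \eqref{eq:period}.

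Let $r_j$ be the coefficient of $\zeta^{j-1}$ in $\sum_\nu\Res\sigma_{f_\zeta}(y_\nu,df_\zeta)$. By Taylor's formula $r_j\in\Fa_b^j$, and $r_1$ maps to $c(\mathrm{ob})$. If $p=2$, write $\sigma=d\eta+2\sigma'$ near $f(z_\nu)$. The form $d\eta$ contributes $\partial_\zeta\Res f_\zeta^*\eta$, so $r_2\in2\Fa_b^2$. Hence \eqref{eq:period} is an expansion of order $b$.

\emph{Step 3.} Let $b'$ be the minimum of $b$ and the valuation of $h_i$. By (G1) and \eqref{eq:log}, $\log_\CG(h_i)$ is an expansion of order $b'$ of the same function. Step 1 gives $r_1\equiv h_i$ modulo $\varpi^{2b'}$. As $r_1\in\Fa_b$, this forces $b'=b$, and both assertions follow.
\end{proof}

\section{Frobenius covers}

\subsection{Overview}
Let $\pi:C\to Y$ be a prestable curve over a noetherian $\BF_p$-scheme, and let $F:C\to C'$ be the relative Frobenius. There is an exact sequence
\[
0\to\CO_{C'}\to F_*\CO_C\xrightarrow{\ d\ }F_*\omega_C\xrightarrow{\ \sC\ }\omega_{C'}\to0,
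\]
where the Cartier operator $\sC$ is the trace of $F$. The sheaf $\CB=F_*\CO_C/\CO_{C'}$ is flat over $Y$. At a node both facts are seen on the basis $1,x^i,y^j$. In particular, a map $f$ from $C$ to a $Y$-scheme has $df=0$ if and only if $f=f'\circ F$ for a unique $f'$.

Let $(\CT,\sigma)$ be a symplectic vector bundle of rank $2n$ on $C'$. We study the complex
\[
\sK=R\pi_*(\CT\otimes\CB),
\]
which for $\CT=f'^*T_\CX$ governs the deformations of $f$ normal to the maps that factor through $F$. It is perfect in degrees $0$ and $1$, and has rank $0$ by Riemann--Roch.

\subsection{A maximal isotropic subbundle}\label{ss:iso}
For odd $p$ we call every $\CT$ \emph{admissible}. For $p=2$ we call $\CT$ admissible if, on the members of an open cover, there are bilinear forms $b_i$ with $b_i-b_i^t=\sigma$ and with the following property. The quadratic forms $q_i(v)=b_i(v,v)$ differ locally by sums of terms $g\,\ell(v)^2$, where $\ell$ is linear and $dg=0$.

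Pullbacks of $T_\CX$ are admissible by (G3). To see this, write $\sigma=d\eta$ with $\eta=\sum\eta_jdx^j$, and put $b(v,v')=\sum\partial_i\eta_j\,v^iv'^j$. Then
\[
b(v,v)=v(\eta(v))-\eta(v^{[2]})
\]
does not depend on the coordinates. For closed $\eta$ it equals $\sum\partial_j\eta_j\,(v^j)^2$, and $\partial_i\partial_j\eta_j=\partial_j^2\eta_i=0$.

Assume that $Y$ is affine, and let $\nabla$ be the canonical connection on $F^*\CT$. By Serre duality and the sequence above, $\langle\xi,z\rangle=\tr\sigma(z,\nabla\xi)$ defines an isomorphism
\begin{equation}\label{eq:dual}
H^0(\sK\otimes\mathcal M)\cong\Hom(H^1(\sK),\mathcal M)
\end{equation}
for every $\CO_Y$-module $\mathcal M$. For a vector bundle $E$, we give $E\oplus E^\vee$ the quadratic form of evaluation.

\begin{lemma}\label{lem:iso}
Let $\CT$ be admissible and let $E\to H^1(\sK)$ be a surjection from a vector bundle. It extends to a presentation $\sK\simeq[\CN\xrightarrow{\partial}E]$, and there is a map $\theta:\CN\to E^\vee$ such that:
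\begin{enumerate}
\item[(a)] $\theta\xi=\langle\xi,-\rangle$ for all $\mathcal M$ and all $\xi\in H^0(\sK\otimes\mathcal M)\subset\CN\otimes\mathcal M$;
\item[(b)] $(\partial,\theta)$ embeds $\CN$ as a maximal isotropic subbundle of $E\oplus E^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone of a lift $E[-1]\to\sK$ is a vector bundle $\CN$ of the same rank as $E$. By \eqref{eq:dual} we have $\operatorname{coker}\partial\cong\operatorname{coker}\partial^\vee$. A lift $E\to\CN^\vee$ of this isomorphism gives a map $\theta$ satisfying (a). Taking residue fields for $\mathcal M$ shows that $(\partial,\theta)$ is injective on fibers.

We may change $\theta$ by $\mu\partial$ for any $\mu:E\to E^\vee$. So it suffices to show that the quadratic form $(\theta x)(\partial x)$ lies in $\mathfrak i^2$, where $\mathfrak i\subset\operatorname{Sym}\CN^\vee$ is generated by the coordinates of $\partial x$. The tautological vector $x$ is a section $\xi$ of $\CT\otimes\CB$ modulo $\mathfrak i$. The obstruction to lifting it modulo $\mathfrak i^2$ is $z=[\partial x]$. We must show that $\langle\xi,z\rangle=0$.

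Work modulo $\mathfrak i^2$, and lift $\xi$ to local sections $x_i$ of $F^*\CT$. Then $x_j-x_i=y_{ij}+z_{ij}$, where $y_{ij}$ is a section of $\CT$ and $z_{ij}\in F^*\CT\otimes\mathfrak i$ represents $z$. For any bilinear form $b$ on $\CT$ with $b-b^t=\sigma$, the Leibniz rule gives
\[
\sC\,b(x_j,\nabla x_j)-\sC\,b(x_i,\nabla x_i)=\sC\,\sigma(z_{ij},\nabla x_i).
\]
The trace of the cocycle on the right is $\langle\xi,z\rangle$. For odd $p$ we take $b=\sigma/2$ and see that the cocycle is a coboundary.

For $p=2$ it differs from a coboundary by the terms $\sC\,(b_j-b_i)(x_j,\nabla x_j)$. Locally $b_j-b_i$ is the sum of an alternating form and of forms $g\,\ell\otimes\ell$ with $dg=0$. The alternating form gives an exact differential, which $\sC$ kills. The others give $g\,\sC(\psi\,d\psi)=g\,d\psi'=d(g\psi')$, where $\psi=\ell(x_j)$ and $\psi'$ is its pullback to $C'$. The trace on $H^1(\omega_{C'})$ factors through the Cartier operator of $C'$, so it vanishes on cocycles of locally exact forms.
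\end{proof}

\subsection{The parity}\label{ss:parity}
On each fiber we have $\CN\cap E^\vee=H^0(\CT\otimes\CB)$. The intersection of two maximal isotropic subbundles has locally constant parity. So $h^0(\CT\otimes\CB)$ is locally constant modulo $2$ for admissible $\CT$.

In characteristic $2$, the quotient of an $\SO_{2n+1}$-bundle by its radical is a symplectic bundle. It is admissible, because a change of local splitting alters the quadratic form by the square of a linear form. Let $w\in H^2_{\mathrm{fl}}(-,\mu_2)$ be the obstruction to lifting the bundle to $\Spin_{2n+1}$. On a curve over an algebraically closed field we have $H^2_{\mathrm{fl}}(\mu_2)=\Pic/2$, so $w$ has a total degree in $\BZ/2$.

\begin{lemma}\label{lem:parity}
Let $Y=\Spec\bk$. If $p$ is odd, then $h^0(\CT\otimes\CB)$ is even. If $p=2$ and $\CT$ comes from an $\SO_{2n+1}$-bundle, then $h^0(\CT\otimes\CB)\equiv\deg w$ modulo $2$.
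\end{lemma}

\begin{proof}
Both sides are deformation invariant. For $\deg w$, lift the bundle to $\mathrm{GSpin}_{2n+1}$ and use the degree of the spinor norm. Principal bundles on curves are unobstructed, so we may assume that $C$ is smooth. The components of the stack of bundles are then indexed by the fundamental group of the structure group \cite{DS}. For odd $p$ we may thus take $\CT=\CO^{2n}$, and the claim is clear. For $p=2$ we may take $\CT=\mathcal L\oplus\mathcal L^{-1}\oplus\CO^{2n-2}$, with $w=c_1(\mathcal L)$. Here $\CB$ is a theta characteristic, so $h^0(\mathcal L\otimes\CB)-h^0(\mathcal L^{-1}\otimes\CB)=\deg\mathcal L$.
\end{proof}

Let $Z$ be a smooth variety over $\bk$ of characteristic $2$ with a locally exact symplectic form. Functions with $dg=0$ are squares, so the quadratic forms of Section~\ref{ss:iso} satisfy $q_i-q_j=\ell_{ij}^2$ for a unique cocycle of linear forms $\ell_{ij}$. This cocycle glues the bundles $\CO\oplus T_Z$, with forms $x^2+q_i$, to a canonical $\SO_{2n+1}$-bundle lifting $T_Z$. We denote its obstruction class by $w_Z$.

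\section{Gromov--Witten theory and Noether--Lefschetz theory}

\subsection{The relation}
Consider a good family. Put $\beta=p^m\gamma$ and $\beta_i=p^{m-i}\gamma_i\in H_2(X_i,\BZ)$. Fix a prime $\ell\neq p$, and identify the $\ell$-adic cohomology of each $X_i$ with that of $X_\bk$.

\begin{thm}\label{thm:rel}
Assume that $(-1)^{h^0(f'^*T_\CX\otimes\CB)}$ has the same value $\varepsilon$ for all stable maps $f'$ to $X_\bk$ of class $\beta/p$. Then
\[
\sum_{i=0}^{m-1}e_i\Big(\CC(\beta_i)-\CC(\beta_m)-\varepsilon\,p^{\kappa}\,\CC(\beta_i/p)\Big)=0 .
\]
\end{thm}

For odd $p$ the assumption holds with $\varepsilon=1$ by Lemma~\ref{lem:parity}. In the proof we write $h=h_m$, $h'=h_{m-1}$, $\Phi=\Phi_m$ and $V=V_m$. By \eqref{eq:Phi},
\begin{equation}\label{eq:ram}
h=h'\Phi\qquad\text{and}\qquad p\in h'^2V .
\end{equation}

\subsection{Moduli spaces and charts}
Let $M$ and $M'$ be the open and closed substacks of $\Mbar_{g,N}(\CX/R)$ whose special fibers consist of the maps of class $\beta$ and $\beta/p$. The Berthelot--Ogus isomorphism respects cycle classes \cite{BO,GM}. So the geometric generic fiber of $M$ over $V_i$ is $\Mbar_{g,N}(X_i,\beta_i)$, and similarly for $M'$ when $i<m$.

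Both are proper quotient stacks with finite diagonal \cite{AO}, though they need not be Deligne--Mumford. We use the Chow groups of \cite{EG2}. Such a stack has a finite cover by a scheme \cite{EHKV}. Lifting cycles to the cover defines proper pushforward with rational coefficients also for non-representable maps, compatibly with Gysin maps. Both stacks are representable over the smooth stack $\FM_R$ of prestable marked curves. The relative obstruction theory $R\pi_*f^*T_\CX$ defines $[M]^\vir$ and $[M']^\vir$ as in \cite{BF}.

The stack $M$ is the quotient by a general linear group of a scheme that is quasi-projective over a smooth scheme of embedded prestable curves. Approximate the classifying stack as in \cite{EG2} and apply Jouanolou's trick. We obtain a smooth map $T\to M$ from an affine scheme, such that pullback is injective on the Chow group of $M_\bk$ in the degree we need. We also obtain a closed embedding of $T$, with ideal $I$, in an affine scheme $U$ smooth over $\FM_R$.

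As $T$ is affine, its induced obstruction theory is represented by a map of complexes
\[
[E^\vee\to\Omega_{U/\FM}|_T]\longrightarrow[I/I^2\to\Omega_{U/\FM}|_T].
\]
After replacing $U$ by an affine \'etale neighbourhood of $T$, the bundle $E$ extends to $U$ and this map lifts to a section $s$ of $E$ with zero scheme $T$. The pullback of $[M]^\vir$ is $e(E,s)[U]$. The class of $s$ modulo $I^2$ is the obstruction to extending the universal map. We extend the cosection $E|_T\to R^1\pi_*f^*T_\CX\to\CO_T$ to a section $c$ of $E^\vee$. From now on we shrink $U$ around its special fiber whenever needed.

At a closed point of the special fiber, integral dependence on an ideal can be tested on discrete valuation rings finite over $W$. (Take general curves through closed points of a normalized blow-up.) So Proposition~\ref{prop:sr} gives, for every extension $c$,
\begin{equation}\label{eq:int}
h\in\overline I\qquad\text{and}\qquad c(s)-h\in\overline{I^2}.
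\end{equation}
In particular $h$ is nilpotent on $M$. Likewise $h'$ is integral over the ideal of $M'$ in any chart.

\subsection{The Frobenius locus}
Let $\CY'=M'\otimes_RV/(h')$. Let $\CY\subset M\otimes_RV/(h')$ be the zero locus of the cosection. Both have characteristic $p$, and $\CY'$ has the same Chow groups as $M'_\bk$. By Serre duality $\CY$ is the locus $df=0$. Hence
\[
\CY=\CY'\times_{\FM,\Fr}\FM ,
\]
where $\Fr:C\mapsto C'$ is the Frobenius of $\FM_{\BF_p}$. The projection $\phi:\CY\to\CY'$ is flat.

The preimage $Y$ of $\CY$ in $T$ is cut out in $U_V=U\otimes_RV$ by the ideal $J=(s,c,h')$. Apply Lemma~\ref{lem:iso} on $Y$ to $\CT=f'^*T_\CX$ and the surjection $E|_Y\to R^1\pi_*f^*T_\CX\to H^1(\sK)$. We obtain a maximal isotropic subbundle $\CN\subset(E\oplus E^\vee)|_Y$.

\begin{lemma}\label{lem:locus}
{\rm(a)} On $U_V$, the ideal $J$ is integral over $(s,c)$.

{\rm(b)} For a suitable extension $c$, there is $x\in\CN\otimes J/J^2$ with $(s,c)\equiv(\partial x,\theta x)$ modulo $J^2$.

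{\rm(c)} View $x$ as a section of $\CN$ on the normal cone $C_{Y/U_V}$. Then $e(\CN,x)[C_{Y/U_V}]$ is the pullback to $Y$ of $\phi^*\Phi^![M']^\vir$.
\end{lemma}

\begin{proof}
(a) Consider a point of $U_V$ with values in a ring $V'$ as in Proposition~\ref{prop:sr}. Suppose that $s$ and $c$ vanish modulo $\varpi h'$. By \eqref{eq:ram} the ring $V'/(\varpi h')$ has characteristic $p$, so over it $f=f'\circ F$. Proposition~\ref{prop:sr} for $f'$ gives $h'\in(\varpi h')$, which is absurd.

(b) Let $Y_2\subset U_V$ be defined by $J^2$. It has characteristic $p$ by \eqref{eq:ram}. Let $I_2=(I+J^2)/J^2$ be the ideal of $T\cap Y_2$. Locally on the curve, extend $f$ from $T\cap Y_2$ to maps $f_i$ over $Y_2$, and extend $f'$ from $Y$ to maps $f_i'$ over $Y_2$. The differences $x_i=f_i-f_i'\circ F$ are sections of $F^*\CT\otimes J/J^2$, and
\[
df_i=\nabla x_i,\qquad x_j-x_i=(f_j-f_i)-(f'_j-f'_i).
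\]
The last term is a section of $\CT\otimes J/J^2$, and $f_j-f_i$ has coefficients in $I_2$. So the $x_i$ glue to a class $\xi\in H^0(\sK\otimes J/(I+J^2))$. The first equation and Lemma~\ref{lem:iso}(a) give $c=\theta\xi$ on $T\cap Y_2$. The second shows that the connecting map sends $\xi$ to the image in $H^1(\sK\otimes I_2)$ of the obstruction class $[s]$. Therefore $\xi$ has a lift $x\in\CN\otimes J/J^2$ with $\partial x=s$. The sections $c|_T$ and $\theta x$ agree on $T\cap Y_2$, so they have a common extension to the affine scheme $U$.

(c) By (a), the section $x$ vanishes only along the vertex of the cone, so the class is defined. The class $\Phi^![M']^\vir$ is the virtual class of $M'_V$ over $\FM_V$. Since $h'$ is integral over the ideal of $M'_V$ in any chart, the intrinsic normal cone of $\CY'$ maps finitely to that of $M'_V$, preserving the fundamental cycle. So we may compute this virtual class from the cone of $\CY'$.

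We claim that $\phi$ pulls back the intrinsic normal cone of $\CY'$ over $\FM_V$ to that of $\CY$. By \eqref{eq:ram}, $p$ lies in the square of the ideals of $\CY'$ and $\CY$ in any chart. Their intrinsic normal sheaves can therefore be computed over $\FM_{V/(p)}$, where flat base change along $\Fr$ identifies them. Equality of the two subcones is a local question. On the $p$-adic completion of a smooth affine chart of $\FM$, Frobenius has a flat lift, and normal cones commute with flat base change. This proves the claim.

By Siebert's formula \cite{Si}, the pullback of $\phi^*\Phi^![M']^\vir$ to $Y$ is thus the part of the expected dimension of
\[
c_\bullet\big(T_{U/\FM}-T_{T/M}-R\pi_*\CT\big)\cap s(Y,U_V),
\]
where $c_\bullet$ is the total Chern class and $s(Y,U_V)$ the Segre class. In $K$-theory we have $T_{U/\FM}-T_{T/M}-E=R\pi_*F^*\CT=R\pi_*\CT+\sK$. So the argument of $c_\bullet$ is $E+\sK=\CN$, and the expression equals $e(\CN,x)[C_{Y/U_V}]$.
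\end{proof}

\subsection{Localization}
Appendix~\ref{app} attaches an operation $\sqrt e(\mathsf a,\mathsf b)$ on Chow groups to sections $\mathsf a$ of a vector bundle and $\mathsf b$ of its dual with $\mathsf b(\mathsf a)=0$. On $M_{\mathrm{red}}$ we can apply it to the functions $\Phi$ and $-h'$.

\begin{prop}\label{prop:loc}
In $A_*(M_\bk)$ we have $\sqrt e(\Phi,-h')[M]^\vir=\varepsilon\,\phi^*\Phi^![M']^\vir$.
\end{prop}

\begin{proof}
We check this on $T$, with $c$ as in Lemma~\ref{lem:locus}(b). By \eqref{eq:int}, on the normalized blow-up of $I$ the function $c(s)-h$ is a section of the invertible ideal $I^2$. The maps $\mu:E\to E^\vee$ with $(\mu s)(s)=c(s)-h$ form an affine bundle $U^\sharp$ over this blow-up. On $U^\sharp$ the sections $(s,\Phi)$ of $E\oplus\CO$ and $(c-\mu s,-h')$ of its dual pair to zero. Apply (A3) once to each of the two summands. This gives
\begin{equation}\label{eq:two}
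\sqrt e(\Phi,-h')\,e(E,s)[U^\sharp]=\sqrt e(s,c-\mu s)[U^\sharp_V]
\end{equation}
on the preimage of $T_\bk$. The right side is supported there by Lemma~\ref{lem:locus}(a).

Deform $U_V^\sharp$ to the normal cone $C^\sharp$ of the preimage of $Y$, dividing both sections by the deformation parameter. By Lemma~\ref{lem:locus}(a) the zero set does not change. By (A1) the right side of \eqref{eq:two} becomes $\sqrt e(\partial x,\theta x-\mu\partial x)[C^\sharp]$.

The pair $(\partial x,\theta x-\zeta\mu\partial x)$ on $C^\sharp$ is isotropic for $\zeta=1$. It is isotropic for $\zeta=0$ because $\CN$ is. Hence it is isotropic for all $\zeta$, and its zero locus does not depend on $\zeta$. By (A1) and (A2) the right side of \eqref{eq:two} equals $\varepsilon\,e(\CN,x)[C^\sharp]$.

Now $\mu$ occurs on neither side. We descend the identity along the affine bundle, push it forward from the blow-up to $U$, and apply Lemma~\ref{lem:locus}(c).
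\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Since $h$ is nilpotent on $M$ and $h'$ on $M'$, we can write
\[
[M]^\vir=\sum_{i\leq m}z_i,\qquad[M']^\vir=\sum_{i<m}z_i',
\]
with $z_i$ and $z_i'$ supported over $V_i$. The period has a simple zero at the generic point of $V_i$. So the family is transverse there to the Noether--Lefschetz locus, and $z_i$, $z_i'$ restrict on the generic fiber to the reduced virtual classes. This is the local form of the Gromov--Witten/Noether--Lefschetz relation (\cite[Sec.~3]{MP}, \cite[Sec.~4]{O1}).

Let $\mathrm{sp}$ denote specialization over $V_i$. For $i<m$, $h'$ vanishes on $V_i$ and $\Phi$ has valuation $e_i$. On $V_m$, $\Phi$ vanishes and $h'$ has valuation $\sum_{i<m}e_i$. By (A2), Proposition~\ref{prop:loc} reads
\begin{equation}\label{eq:cycles}
\sum_{i<m}e_i\big(\mathrm{sp}(z_i)-\mathrm{sp}(z_m)\big)=\varepsilon\sum_{i<m}e_i\,\phi^*\mathrm{sp}(z_i').
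\end{equation}

Next, $\phi_*\phi^*$ is multiplication by $p^{3g-3+N}$. Indeed, let $B\to\FM_{\BF_p}$ be a smooth chart of relative dimension $r$, and take a geometric point of $B$. The fiber of the Frobenius of $B$ over it has length $p^{\dim B}$. It is finite flat of degree $p^r$ over the corresponding fiber of $\Fr$.

Finally, $\phi$ commutes with the evaluation maps and covers Frobenius on $\Mbar_{g,N}$. The class $\alpha$ is algebraic and defined over $\BZ$, so $\Fr^*\alpha=p^{\deg\alpha}\alpha$. Hence for every cycle $z$ on $M'_\bk$,
\[
\ev_*(\tau^*\alpha\cap\phi^*z)=p^{\kappa}\ev_*(\tau^*\alpha\cap z).
\]
Apply $\ev_*(\tau^*\alpha\cap-)$ to \eqref{eq:cycles}. Since specialization commutes with $\ell$-adic cycle classes, we obtain the theorem.
\end{proof}

\section{Construction of good families}

\subsection{The formal Brauer group}\label{ss:br}
Let $\CS$ be smooth and projective over $R'=W[[t_1,\dots,t_q]]$. Assume that its special fiber has $h^2(\CO)=1$, and either has $h^1(\CO)=h^3(\CO)=0$ or is an abelian surface. Then $\mathfrak n\mapsto H^2(\CS,1+\CO\otimes\mathfrak n)$ is a one-dimensional formal group $\CG$ over $R'$, and its logarithm is induced by the usual one \cite{AM,St}. We choose a coordinate on it.

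Let $L$ be a line bundle on the fiber over the $W$-point $t_1=\dots=t_q=0$. Lift its transition functions to functions $g_{ij}$ on the formal completion of $\CS$. The cocycle $g_{ij}g_{jk}g_{ki}$ defines a point $x_L\in(t_1,\dots,t_q)$ of $\CG$. It is additive in $L$ and is the obstruction to extending $L$. The horizontal extension of $c_1(L)$ is represented by $d\log g_{ij}$ together with $\log(g_{ij}g_{jk}g_{ki})$. So its image in $H^2(\CO)$ is $\log_\CG(x_L)$ times a generator.

Suppose now that $R'=R$, that $x_L=t$, and that (G2) and \eqref{eq:log} hold. Then $L^{p^i}$ extends to a line bundle $L_i$ over $V_i$.

\begin{lemma}\label{lem:div}
If $\NS(\CS_\bk)$ has no $p$-torsion, then for $1\leq i\leq m$ the class of $L_i$ on the geometric generic fiber is not divisible by $p$.
\end{lemma}

\begin{proof}
Otherwise a $p$-th root of this class is represented by a line bundle over a finite extension $V'$ of $V_i$. On the special fiber it is algebraically equivalent to $L^{p^{i-1}}$. As $\Pic^0$ is smooth, we may twist it so that it agrees with $L^{p^{i-1}}$ modulo $t$. Then the obstruction $h_{i-1}$ vanishes in $V'$. By \eqref{eq:Phi} so does $p$, a contradiction.
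\end{proof}

\subsection{Arbitrary deformation type}\label{ss:general}

\begin{prop}\label{prop:general}
Let $(X,H)$ be a polarized irreducible holomorphic-symplectic variety. For all but finitely many $p$ the following holds. Let $\lambda\in\Lambda$ be a primitive Hodge class with $\lambda\cdot H>0$ that is not proportional to $H^{2n-1}$ modulo $p$. Then for every $m$ there is a good family with fiber $X$ and class $\gamma=\lambda$, in which all $\gamma_i$ are primitive.
\end{prop}

\begin{proof}
Choose a polarized family through $(X,H)$ over a smooth affine variety, whose Kodaira--Spencer map is an isomorphism onto the $H$-primitive part of $H^1(T)\cong H^1(\Omega^1)$. Spread out the family, the base point and generators of $\Pic(X)$ over a smooth finitely generated $\BZ$-algebra $B\subset\BC$. After shrinking we may assume:
\begin{itemize}
\item the Hodge cohomology is free, and the Hodge--de Rham spectral sequence degenerates;
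\item there is a closed non-degenerate relative $2$-form $\sigma$, and the condition on the Kodaira--Spencer map persists;
\item $2H^{2n}$ is invertible, and $(x,y)=\int xyH^{2n-2}$ is a perfect pairing on $H^2_{\mathrm{dR}}$ and on $\Pic(X)\otimes B$.
\end{itemize}
For almost all $p$, Hensel's lemma embeds $B$ in $W$, and we choose $\overline K\cong\BC$ compatibly. We also discard the primes at which $H^{2n-2}:H^2(X,\BZ)\to\Lambda$ is not an isomorphism. None of these choices involves $\lambda$. Completing along the base point gives a family over $R'=W[[t_1,\dots,t_q]]$ as in Section~\ref{ss:br}.

Write $b\lambda=L\cdot H^{2n-2}$ with $L\in\Pic(X)$ and $p\nmid b$. The classes $L$ and $H$ are independent modulo $p$. As the pairing on $\Pic(X)\otimes\bk$ is perfect, they remain independent in $H^1(X_\bk,\Omega^1)$. The linear part of $x_L$ is the product of the Kodaira--Spencer class with $c_1(L)$, so it is nonzero modulo $p$. We may therefore assume $x_L=t_1$.

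We claim that $[p^m]_\CG(t_1)\notin pR'$. Otherwise $L^{p^m}$ extends over $R'/(p)$. Take the $H$-primitive part of its crystalline Chern class, and divide it by the largest possible power of $p$. We get a horizontal section $\xi$ of $H^2_{\mathrm{dR}}$ over $R'$ which is nonzero modulo $p$, and on which Frobenius acts as multiplication by $p$. Modulo $p$, Frobenius factors through an injection of the Frobenius pullback of $H^2(\CO)$. Hence $\xi$ maps to zero in $H^2(\CO)$ modulo $p$, that is, $(\xi,\sigma)\equiv0$. Differentiating shows that $\xi$ is also orthogonal modulo $p$ to the first and second derivatives of $\sigma$. Together with $\sigma$ these span the primitive cohomology. This contradiction proves the claim.

Restrict to $R$ by $t_1=t$ and $t_j=t^{n_j}$, with rapidly growing $n_j$. Then (G2) holds. Since $\sigma$ pairs perfectly with $H^2(\CO)$, the period of $\lambda$ is a unit times $\log_\CG(t)$. Rescaling $\sigma$ gives (G1), and (G3) is empty. Put $\gamma_i=L_i\cdot H^{2n-2}/b$. Away from $p$ this class corresponds to $p^i\lambda$, so it is integral and primitive there. At $p$ the same holds by Lemma~\ref{lem:div}, which applies because $\Pic(X_\bk)[p]\subset H^0(\Omega^1)=0$.
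\end{proof}

\subsection{Generalized Kummer varieties and Hilbert schemes}

\begin{prop}\label{prop:series}
In case II let $p\nmid D$, and fix $m$, $r$ and an even integer. There is a good family of Hilbert schemes, respectively generalized Kummer varieties, of a family of surfaces $\CS$ over $R$, with
\[
\gamma=\lambda+rA,\qquad\gamma_i=\lambda_i+p^irA .
\]
Here $\lambda$ and the $\lambda_i$ are primitive classes on the surfaces, and $\lambda^2$ is the given integer.
\end{prop}

\begin{proof}
We start from a surface $S_\bk$ whose formal Brauer group has height $2$ and whose N\'eron--Severi group contains a hyperbolic plane. In the abelian case take the product of an ordinary and a supersingular elliptic curve. In the K3 case take its Kummer surface if $p$ is odd. For $p=2$ take a general elliptic K3 surface
\[
y^2+z^2xy+g_6(z)\,y=x^3+g_8(z)\,x+g_{12}(z),\qquad\deg g_j=j .
\]
It has height $2$ as soon as the coefficient of $z^3$ in $g_6$ is nonzero \cite[\S2]{Ar}. Choose a primitive class $L$ of the given square and an ample class $H$, such that $L\cdot H>0$ and $L$, $H$ are independent modulo $p$.

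The deformation space of $S_\bk$ is formally smooth over $W$, with tangent space $\mathrm{Fil}^1/\mathrm{Fil}^2$ of $H^2_{\mathrm{dR}}$. The loci where $L$ and $H$ extend are each given by one equation. The Hasse invariant is $(\sigma_S,\sigma^c)$, where $\sigma_S$ is the $2$-form and $\sigma^c$ is a horizontal generator of the image of Frobenius modulo $p$. The differentials of these three functions are the pairings with $c_1(L)$, $c_1(H)$ and $\sigma^c$.

We check that they are independent. As the height is finite, $H^2_{\mathrm{cris}}$ is the direct sum of its parts of slope $<1$, $=1$ and $>1$ \cite[Thm.~1.6.1]{Ka}. Modulo $p$, the first contains $\sigma^c$ and the last contains $\mathrm{Fil}^2$. The middle one contains $\NS\otimes W$ as a direct summand \cite[II.5]{Il}. This proves the independence.

Hence there is a smooth formal curve $\operatorname{Spf}R$ in the deformation space on which $H$ extends, the Hasse invariant vanishes modulo $p$, and $x_L=t$. It carries a projective family $\CS$. Modulo $p$ the group $\CG$ has constant height $2$, so $[p]_\CG(x)$ is a unit times $x^{p^2}$. This gives (G2) and \eqref{eq:log}. The Cartier operator on $2$-forms is dual to Frobenius on $H^2(\CO)$, so $\sigma_S$ is locally exact modulo $p$. Let $\lambda$ and $\lambda_i$ be the classes of $L$ and $L_i$. They are primitive, at $p$ by Lemma~\ref{lem:div} and away from $p$ by specialization.

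Mukai's pairing on $\operatorname{Ext}^1(I,I)_0$ is a non-degenerate form $\sigma$ on the smooth $R$-scheme $\CS^{[n]}$. It is alternating and closed, and on reduced subschemes it is the sum of the forms $\sigma_S$, because these identities hold in characteristic $0$. Modulo $p$ its image under the Cartier operator vanishes on a dense open set, hence everywhere. So (G3) holds. In the abelian case the map $\CS\times K_n(\CS)\to\CS^{[n+1]}$ is \'etale, since $p\nmid n+1$, and it pulls $\sigma$ back to an orthogonal sum. Thus $K_n(\CS)$ inherits these properties.

The period of $\lambda+rA$ is the period of $\lambda$ on $\CS$, which gives (G1) after rescaling $\sigma$. Let $\delta=c_1(\CO^{[n]})$, respectively the restriction of $c_1(\CO^{[n+1]})$. The class $\gamma$ has positive degree for the polarization $jH+\delta$ with $j\gg0$. Finally, by hard Lefschetz, $\gamma$ is a polynomial in $L,H,\delta$ with rational coefficients, and $\gamma_i/p^i$ is the same polynomial in $L_i/p^i,H,\delta$. This gives (G4).
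\end{proof}

\subsection{The sign}

\begin{lemma}\label{lem:sign}
Let $p=2$ in Proposition~\ref{prop:series}. Every stable map $f'$ to $X_\bk$ satisfies
\[
h^0(f'^*T_\CX\otimes\CB)\equiv\deg f'^*\delta\pmod 2 .
\]
\end{lemma}

\begin{proof}
Write $S$ for $S_\bk$. The tangent bundle of $S^{[n+1]}$ restricts to $T\oplus\CO^2$ on $K_n(S)$. So it suffices to treat $Z=S^{[n]}$, for both kinds of surface. By Lemma~\ref{lem:parity} we must find the degree of $w_Z$ on curves.

\emph{Step 1.} We show that $w_S$ has even degree on every curve. For abelian $S$ this follows from Lemma~\ref{lem:parity}, since $T_S$ is trivial. For a K3 surface, let $\mathcal E\subset F_*\CO_S/\CO$ be the kernel of $g\mapsto\sC(g\sigma_S)$. In local parameters at a point, $F_*\CO_S/\CO$ has the basis $x,y,xy$, and $\sC(xy\sigma_S)$ does not vanish at the point. So $\mathcal E$ is a bundle of rank $2$, and $d$ induces an isomorphism $F^*\mathcal E\cong\Omega^1_S$. Its determinant is torsion, hence trivial. Thus $T_S$ is induced from an $\SL_2$-bundle by the Frobenius $\SL_2=\Spin_3\to\SO_3\to\Sp_2$. Lemma~\ref{lem:parity} for this $\SO_3$-bundle shows that $h^0$ is always even. The same lemma for the canonical one gives the claim, and settles $n=1$.

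\emph{Step 2.} Let $n\geq2$, and let $\Delta\subset Z$ be the prime divisor of non-reduced subschemes. Let $\Nm(w_S)$ be the norm of $w_S$ along the universal subscheme, which is finite and flat over $Z$. By Step 1 it has even degree on all curves.

On $Z\setminus\Delta$ the $\SO_{2n+1}$-bundle is induced by the homomorphism $\SO_3^n\rtimes\mathfrak S_n\to\SO_{2n+1}$ that identifies the $n$ radicals. This lifts to $\Spin_3^n\rtimes\mathfrak S_n\to\Spin_{2n+1}$, because $\Spin_3$ is simply connected and $\Spin_{2n+1}(\bk)=\SO_{2n+1}(\bk)$. On the kernels the lift is the product $\mu_2^n\to\mu_2$. So $w_Z=\Nm(w_S)$ on $Z\setminus\Delta$. The Brauer group of $Z$ injects into that of $Z\setminus\Delta$, and the Kummer sequence gives
\[
w_Z=\Nm(w_S)+j[\Delta],\qquad j\in\{0,1\}.
\]

\emph{Step 3.} We test this on the exceptional curve $A\cong\p^1$. There $\CB=\CO(-1)$, and up to a trivial summand of even rank we may assume $n=2$. At $I=(y,x^2)$, the space $\Hom(I,\CO/I)$ is graded by the scaling of the local coordinates. Its pieces of degree $0,-1,-2$ have rank $1,2,1$. Along $A$ the first piece is $T_A=\CO(2)$, the last is its dual, and the middle one has degree $0$. The translations map $\CO^2$ to the middle piece. In characteristic $2$ we have $\partial_xI\subset I$, so the image is a subbundle $\CO(1)$. Hence
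\[
T_Z|_A=\CO(2)\oplus\CO(1)\oplus\CO(-1)\oplus\CO(-2),\qquad h^0(T_Z|_A\otimes\CB)=3 .
\]
It follows that $j=1$ and that $\Delta\cdot A$ is odd. The discriminant of the algebra $\CO^{[n]}$ shows that $-2\delta$ is a positive integer multiple of $\Delta$. Since $\delta\cdot A=\pm1$, we get $\Delta\equiv-\delta$ numerically.
\end{proof}

\section{Results}

\subsection{Comparison of the branches}
In case I we take $D$ even, as in Lemma~\ref{lem:orbit}, and divisible by all primes excluded in Lemma~\ref{lem:list} or in Proposition~\ref{prop:general} for one of the $(X^{(j)},H_j)$.

Let $\beta=ad(\lambda+rA)$ be as in the theorems, with $d>1$. Choose a prime $p|d$, and let $p^m$ be its exact power in $d$. By (P1) we are free to change $\beta$ by parallel transport. So by Lemma~\ref{lem:list} and Proposition~\ref{prop:general}, or by Proposition~\ref{prop:series}, we may assume that $\lambda+rA$ is the class of a good family. Multiply this class by $ad/p^m$, which is prime to $p$, and rescale $\sigma$. We obtain a good family with
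\[
\beta=\beta_0,\qquad\beta_i=a\,(d/p^i)\,(\lambda_i+p^irA),\qquad\lambda_i\text{ primitive}.
\]
Each $\beta_i$ again has the form considered in the theorems, and $[\beta_i]=[\beta]$. By Lemmas~\ref{lem:parity} and~\ref{lem:sign}, Theorem~\ref{thm:rel} applies with $\varepsilon=(-1)^{[\beta]+[\beta/p]}$.

\begin{lemma}\label{lem:compare}
For $k|(d/p^i)$ we have $\CP(\beta_i/k)=\CP(\beta/k)$ in $H^*(X_\bk^N,\BQ_\ell)$.
\end{lemma}

\begin{proof}
The ring $R\otimes_W\overline K$ is a domain. So the family ($\CX$ in case I, $\CS$ in case II) is pulled back from a connected complex variety, with the two fibers lying over closed points. For $\nu$ prime to $p$, the identification of $H^*(X_i,\BZ/\nu)$ with $H^*(X,\BZ/\nu)$ is transport along an \'etale path in this variety. It is therefore also transport along a topological path.

Choose such paths for a sequence of $\nu$ that becomes divisible by every integer prime to $p$. Write $\beta/k=av+bA$. The paths carry $\beta_i/k$ to classes $av_\nu+bA$, where $v_\nu$ converges to $v$ at every prime different from $p$. The square of $v_\nu$ is constant, so it equals $v^2$. Since $p\nmid D$, eventually $v_\nu\equiv v$ modulo $D$. By (P1) and (P2),
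\[
\CP(\beta_i/k)=\lim_\nu\CP(av_\nu+bA)=\CP(av+bA).\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:series}}
We show that $\CC(\beta)=\mathcal R(\beta)$ by induction on $d$. The case $d=1$ is trivial. For $d>1$ take the family above, and let $i<m$. Split the sum \eqref{eq:rhs} for $\beta_i$ according to whether $p$ divides $k$. Lemma~\ref{lem:compare} gives
\[
\mathcal R(\beta_i)=\mathcal R(\beta_m)+\varepsilon\,p^\kappa\,\mathcal R(\beta_i/p).
\]
So the relation of Theorem~\ref{thm:rel} holds for $\mathcal R$, and hence for $\CC-\mathcal R$. Apart from $\beta_0=\beta$, which occurs with coefficient $e_0=1$, every class in that relation has a smaller value of $d$. By induction $\CC-\mathcal R$ vanishes on those classes. Therefore it vanishes on $\beta$. \qed

\appendix
\section{Square root Euler classes}\label{app}
We need the localized class of \cite{EG1,OT} for split bundles, also in residue characteristic $2$. Here is a direct construction.

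Let $E$ be a vector bundle of rank $r$ on a scheme $Y$ of finite type over $R$. Let $\mathsf a\in\Gamma(E)$ and $\mathsf b\in\Gamma(E^\vee)$ satisfy $\mathsf b(\mathsf a)=0$, and let $Z$ be their common zero scheme. Consider the smooth quadric bundle
\[
\overline Q=\{v^\vee(v)+xy=0\}\subset\p(E\oplus E^\vee\oplus\CO\oplus\CO)
\]
and its linear subbundles $\{v=y=0\}$ and $\{v=x=0\}$, both of codimension $r$. Intersect a cycle on $\overline Q|_Z$ with each of them, push forward to $Z$, and subtract the second result from the first. By the symmetry $x\leftrightarrow y$, this kills the cycles supported on $\{x=y=0\}$. So it defines a map $A_*(Q|_Z)\to A_{*-r}(Z)$, where $Q=\{y=0,\ x\neq0\}$ is the cone of isotropic vectors in $E\oplus E^\vee$.

The normal cone of $Z$ lies in $Q|_Z$. Composing with the specialization to it gives
\[
\sqrt e(\mathsf a,\mathsf b):A_*(Y)\to A_{*-r}(Z).
\]
Both steps commute with proper pushforward, flat pullback and Gysin maps. So the operation extends to quotient stacks, and the first of the following properties holds.

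\begin{enumerate}
\item[(A1)] The class is constant in flat families over $\mathbb A^1$ whose zero sets lie in a fixed scheme.
\item[(A2)] If $(\mathsf a,\mathsf b)$ is a section $\mathsf n$ of a maximal isotropic subbundle $\CN$, then
\[
\sqrt e(\mathsf a,\mathsf b)=(-1)^{\dim(\CN\cap E^\vee)}\,e(\CN,\mathsf n).
\]
\item[(A3)] If $E=E_1\oplus E_2$, then $\sqrt e(\mathsf a,\mathsf b)=\sqrt e(\mathsf a_1,\mathsf b_1)\circ e(E_2,\mathsf a_2)$ in the Chow group of the zero scheme of $(\mathsf a,\mathsf b_1)$.
\end{enumerate}

In (A2) the specialized cycle lies in $\CN$, where it is equivalent to the pullback of the localized Euler class. It remains to intersect $\p(\CN\oplus\CO)\subset\{y=0\}$ with the two linear spaces in a fiber of $\overline Q$. Two maximal linear subspaces have intersection number $1$ if the underlying vector spaces meet in odd dimension, and $0$ otherwise. With $j=\dim(\CN\cap E^\vee)$, these dimensions are $j+1$ and $j$. The difference of the two numbers is $(-1)^j$.

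For (A3), deform to the normal cone of $\{\mathsf a_2=0\}$, with parameter $\zeta$, and use the sections $(\mathsf a_1,\mathsf a_2/\zeta)$ and $(\mathsf b_1,\zeta\mathsf b_2)$. In $E_2$ the cone is equivalent to the pullback of the localized Euler class. So by (A1) we may assume that $Y$ is the total space of $E_2$ over a base carrying $(\mathsf a_1,\mathsf b_1)$, with $\mathsf a_2$ tautological and $\mathsf b_2=0$. The normal cone of $Z$ is then the product of $E_2$ with the cone for $(\mathsf a_1,\mathsf b_1)$. Away from $\p(E_2)$, the locus $\{v_2^\vee=0\}\subset\overline Q$ is a vector bundle over the quadric bundle of $E_1$. It meets our two linear subbundles transversally, in the corresponding subbundles of its zero section. This proves (A3).

\end{document}
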